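\documentclass[a4paper,runningheads,envcountsame,orivec]{llncs}
\usepackage[headings]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{cite}
\usepackage[unicode,hidelinks]{hyperref}
\title{Triposes over \texorpdfstring{$\infty$}{Infinity}-Toposes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\X}{\mathcal X}
\newcommand{\Spc}{\mathcal S}
\newcommand{\DD}{\mathbb D}
\newcommand{\NN}{\mathbb N}
\newcommand{\pca}{\mathbb A}
\newcommand{\ex}{\mathsf E}
\newcommand{\nat}{\mathsf N}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\PSh}{\operatorname{PSh}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\Sm}{\operatorname{Sm}}
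\newcommand{\Fam}{\operatorname{Fam}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\RT}{\operatorname{RT}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\core}{^{\simeq}}

\begin{document}
\maketitle
\begin{abstract}
A tripos presents a topos by Heyting algebras of predicates. We show that the same data, indexed over an arbitrary Grothendieck $\infty$-topos, present an elementary $\infty$-topos with finite colimits, dependent products, a subobject classifier, and closed univalent universes of untruncated types. Codes for higher sections and universes are not assumed. They are derived from one generic predicate.
Geometric morphisms of triposes induce geometric morphisms of the associated $\infty$-toposes, so every Lawvere--Tierney topology extends to a left exact localization.
Every hypercomplete $\infty$-topos arises from the construction. Since predicates may depend on the higher homotopy of their contexts, every Grothendieck $1$-topos already arises from a tripos on spaces.
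Finally, we construct realizability over every $\infty$-topos, hypercomplete or not. It follows that every $\infty$-topos is a left exact localization of an elementary $\infty$-topos satisfying Church's thesis.
\end{abstract}

\section{Introduction}
The tripos-to-topos construction changes the logic of a mathematical universe. One keeps the contexts of a base topos, prescribes new predicates on them, and obtains a new topos. Only propositions have to be specified, because function types and quotients are produced by the construction. A higher version should do the same when the base is a universe of homotopy types, and it should also produce univalent universes and pushouts. We prove such a theorem over every Grothendieck $\infty$-topos. Its input remains a functor to Heyting algebras. In particular, realizability can be added to any $\infty$-topos without losing any of its higher structure.

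\paragraph*{Background.}
Hyland, Johnstone, and Pitts introduced triposes to treat Heyting-valued sets and realizability together~\cite{HJP80,Hyland82,Pitts02,vanOosten08}. Awodey and Emmenegger proposed an effective $2$-topos~\cite{AE25}, and Anel, Awodey, and Barton announced an effective $\infty$-topos whose spaces of global sections are truncated~\cite{Awodey25}.

Our starting point is Maruyama's higher tripos theory~\cite{Maruyama26a}. There an $\infty$-tripos is a type-valued doctrine. Its axioms supply codes for sections at every finite height, a hierarchy of weak universes, and five closure conditions. These axioms are verified for assemblies by means of projective covers, and further realizability models are treated in~\cite{Maruyama26b}. Dependent products are built by induction on truncation degree, and every object of the resulting category is truncated. Such a category contains no nontrivial $\infty$-topos as a left exact localization. We remove the truncation bound, the projectives, and the higher axioms.

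\paragraph*{Tripos-to-Topos Construction over an $\infty$-Topos.}
Every tripos $P$ on an $\infty$-topos $\B$ determines an elementary $\infty$-topos $\B[P]$ and a left exact functor $\nabla:\B\to\B[P]$ with $\Sub(\nabla I)\cong P(I)$ (Theorem~\ref{thm:main}). Its universes contain all propositions and are closed under sums, identity types, dependent products, and pushouts.

Two results replace induction on truncation degree. The first is a transfer theorem: an implication between effective lifting conditions that holds for simplicial spaces holds in every tripos, uniformly in all dimensions (Theorem~\ref{thm:transfer}). The second is a L\"owenheim--Skolem theorem, derived from the generic predicate. It shows that the small resolutions refining a given resolution form a contractible object (Proposition~\ref{prop:res}). Dependent products and univalence then follow from Quillen's Theorems A and B.

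\paragraph*{Geometric Morphisms and Sheafification.}
A geometric morphism of triposes induces an adjunction with left exact left adjoint, and inclusions induce left exact localizations (Theorem~\ref{thm:geometric}). Hence every Lawvere--Tierney topology on the zero-types of $\B[P]$ extends to all types.

\paragraph*{Recovery of Grothendieck $\infty$-Toposes.}
The tripos of subobjects presents the hypercompletion of its base. A more general recognition theorem shows that hypersheaves on any ordinary site are presented by a tripos on spaces (Theorem~\ref{thm:sheaves} and Corollary~\ref{cor:sheaves}). These triposes send coproducts to products. Over sets, that property forces the topos to be localic, so the higher contexts make an essential difference.

\paragraph*{Realizability over an Arbitrary $\infty$-Topos.}
For each partial combinatory algebra in an $\infty$-topos $\B$, we construct an elementary $\infty$-topos that has $\B$ as a left exact localization and the ordinary realizability topos as its zero-types (Theorem~\ref{thm:real}). The base need not be hypercomplete. For example, parametrized spectra yield an effective $\infty$-topos containing spectra as a full subcategory.

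\paragraph*{Related Work.}
Uemura's cubical assemblies have an impredicative univalent universe~\cite{Uemura19}, and Swan and Uemura obtain Church's thesis in a reflective subuniverse~\cite{SU21}. Sattler announced a constructive $\infty$-groupoid model~\cite{Sattler25}, and Coquand, H\"ofer, and Sattler construct higher sheaf models in a constructive metatheory~\cite{CHS26}. These constructions start from a set-level base. We use Shulman's notion of elementary $\infty$-topos~\cite{Shulman17}; see also~\cite{Rasekh18}. It adds finite colimits and a subobject classifier to the notion of~\cite{AP25} used by Maruyama. We do not claim that $\B[P]$ is exact, and we do not construct a strict model of type theory.

Several ideas are borrowed. Homotopy theory of simplicial objects without choice is developed in~\cite{Brown73,Low14,GHSS22}. Transfer through geometric definitions of weak equivalences is due to Beke~\cite{Beke00}, and our proof trees are dynamical proofs in the sense of~\cite{CLR01}. Sharp maps and their local description are due to Rezk~\cite{Rezk98,Rezk14}. Our universes combine the classifier of families over simplices~\cite{KL21} with classification up to concordance~\cite{BBP19}. Bounding covers to obtain small mapping objects goes back to Makkai~\cite{Makkai96}; see also~\cite{BM14}.

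\paragraph*{Organization.}
Section~\ref{sec:presentations} defines triposes and their simplicial presentations. Section~\ref{sec:construction} states the construction theorem and its functoriality. Section~\ref{sec:applications} treats sheaves and realizability. All proofs are in the appendices.

\section{Triposes and Their Simplicial Presentations}\label{sec:presentations}
We define triposes over an $\infty$-topos and the simplicial objects that take the place of partial equivalence relations. A transfer theorem then supplies their homotopy theory.

We work in ZFC with a universe of small sets containing unboundedly many inaccessible cardinals. Localizations of large categories, and presheaves on them, are formed in a larger universe. An $\infty$-topos without qualification is a Grothendieck $\infty$-topos~\cite{HTT}. We write $\Spc$ for spaces, $\B^\wedge$ for the hypercompletion of $\B$, and $\B_{\le0}$ for its zero-types. Sets are identified with constant objects of $\B$.

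\subsection{Triposes over a Higher Base}
\begin{definition}[Tripos]\label{def:tripos}
A tripos on an $\infty$-topos $\B$ is a functor $P$ from $\B^{op}$ to small Heyting algebras, with adjoints $\exists_f\dashv f^*\dashv\forall_f$ satisfying Beck--Chevalley for pullback squares. We further require an uncountable regular cardinal $\mu$ such that $\B$ is $\mu$-presentable, its $\mu$-compact objects are closed under finite limits, and the following hold.
\begin{enumerate}
\item[(T1)] $f^*$ is injective whenever $f$ is \emph{pure}, meaning that every map from a $\mu$-compact object to the codomain of $f$ lifts along $f$.
\item[(T2)] There is $\tau\in P(\Sigma)$ such that every predicate on a coproduct $I$ of $\mu$-compact objects equals $\chi^*\tau$ for some $\chi:I\to\Sigma$.
\end{enumerate}
\end{definition}
Read in the category of sets, (T1) is automatic and (T2) is the usual generic predicate axiom. Since Heyting algebras form an ordinary category, $P$ factors through the homotopy category of $\B$ and carries no coherence data.

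\begin{example}[Triposes]\label{ex:triposes}
\begin{enumerate}
\item[(a)] Subobjects form a tripos $\Sub$ on $\B$.
\item[(b)] Let $Q$ be an ordinary tripos on $\B_{\le0}$, with Beck--Chevalley for all pullbacks and injective reindexing along epimorphisms. Then $P(I)=Q(\tau_{\le0}I)$ is a tripos on $\B$. Indeed, pure maps are effective epimorphisms, and the truncation of a pullback covers the pullback of the truncations. This includes all triposes on sets and the realizability triposes of partial combinatory algebras in $\B_{\le0}$.
\item[(c)] For a connected space $A$, the power sets of $\pi_0\Map(A,I)$ form a tripos on $\Spc$. For $A=S^1$ it does not factor through $\pi_0I$.
\item[(d)] The quotient of a tripos by a filter in $P(1)$ is a tripos. So are the closed predicates for a nucleus on $P$ that commutes with reindexing.
\end{enumerate}
\end{example}

We use the intuitionistic logic of $P$. A sequent $\varphi\vdash\psi$ is an inequality in a single algebra $P(I)$. If it has set-valued variables, then $I$ is the coproduct over their values, so \emph{every sequent is uniform in those variables}. Finite combinatorial objects are identified with their numerical codes. Let $\nat\in P(\NN)$ be the least predicate with $\vdash\nat(0)$ and $\nat(n)\vdash\nat(n+1)$; it exists by Lemma~\ref{lem:labels}. In Kleene realizability, a realizer of $\nat(n)$ amounts to the number $n$.

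\subsection{Presentations and Uniform Transfer}
For a simplicial object $X$ of $\B$, put $X_*=\coprod_nX_n$. Simplicial operators $\alpha$ act on the right.

\begin{definition}[Presentation]\label{def:presentation}
A presentation is a simplicial object $X$ of $\B$ with an existence predicate $\ex\in P(X_*)$ such that
\[
 \ex(x)\vdash\nat(\dim x),\qquad \ex(x)\wedge\nat(\alpha)\vdash\ex(x\alpha).
\]
Presentations form an $\infty$-category $\G=\G_P$. Its mapping spaces are the components of simplicial maps $f$ with $\ex(x)\vdash\ex(fx)$. For $\varphi\in P(I)$, the \emph{constant presentation} $(I,\varphi)$ is the constant simplicial object with predicate $\nat(n)\wedge\varphi(x)$.
\end{definition}

Let $\DD$ be a finite poset. A \emph{shape} $K$ is a $\DD$-diagram of bisimplicial sets with finitely many nondegenerate cells. We regard it as a diagram of simplicial spaces, calling the second index the space direction. A \emph{point} of $K$ is a cell of space degree zero.

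For $X:\DD\to\G$, the weighted limit $X(K)\in\B$ is defined by $\Map(I,X(K))=\Map(K,\Map(I,X))$. It is a finite limit of the objects $X_{d,n}$, and it sends pushouts along monomorphisms of shapes to pullbacks. For $x\in X(K)$ put
\begin{equation}\label{eq:exists}
 \ex(x):=\nat(K)\wedge\forall v\,\bigl(\nat(v)\to\ex(x(v))\bigr),
\end{equation}
where $v$ ranges over the points of $K$.

\begin{definition}[Effective condition]\label{def:condition}
A cone is a shape $K_c$ with a family of monomorphisms $K_c\to L_{c,j}$ of shapes, called its legs. An effective condition is a recursively enumerated family of cones, with legs enumerated recursively in $c$. A diagram $X:\DD\to\G$ satisfies it if
\[
 \nat(c)\wedge\ex(x)\vdash\exists(j,y)\,\bigl(\nat(j)\wedge\ex(y)\bigr),
\]
where the quantifier is taken along $\coprod_{c,j}X(L_{c,j})\to\coprod_cX(K_c)$.
\end{definition}
For simplicial spaces, this says that every map from $K_c$ extends over some leg.

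\begin{theorem}[Uniform transfer]\label{thm:transfer}
Let $\mathsf H$ and $\mathsf H'$ be effective conditions on $\DD$-diagrams. If $\mathsf H$ implies $\mathsf H'$ for simplicial spaces, then it does so in $\G_P$ for every tripos $P$.
\end{theorem}
The proof turns the implication into a recursive well-founded tree. The generic predicate makes induction on that tree valid in $P$.

Call a map $(K_0\to K_1)\to(L_0\to L_1)$ of arrow shapes \emph{fillable} if its square of realizations has a coherent diagonal filler $|K_1|\to|L_0|$. Below, $F,G$ are finite bisimplicial sets and $\Delta^n$ is discrete in the space direction.

\begin{definition}[Classes of maps]\label{def:classes}
The following conditions define classes of maps in $\G$.
\begin{enumerate}
\item \emph{Weak equivalences}: one cone for every arrow shape $K$, whose legs are the fillable monomorphisms $K\to L$.
\item \emph{Sharp maps}: one cone for every $F\to\Delta^n$ and vertex $i$. Its legs are the monomorphisms $F\to G$ over $\Delta^n$ for which $(F_i\to F)\to(G_i\to G)$ is fillable. Here $F_i$ is the fibre over $i$.
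\item \emph{Acyclic maps}: one cone for every $F\to\Delta^n$. Its legs are the monomorphisms $F\to G$ over $\Delta^n$ for which $|F|\to|G|$ factors through a point.
\item \emph{Kan fibrations} and \emph{trivial Kan fibrations}: the one-legged cones expressing lifting against horn and boundary inclusions, respectively.
\end{enumerate}
A \emph{cofibration} is a levelwise summand inclusion $A\to A'$ such that $\ex_A$ is the restriction of $\ex_{A'}$ and $\ex(a)\vdash[a\in A]\vee[a\notin A]$.
\end{definition}
Here $[x\in J]$ denotes $\exists_m\top$ for a summand inclusion $m:J\to I$. The four conditions are effective, because fillers and null-homotopies are witnessed by finite data in Kan's $\mathrm{Ex}^\infty$.

\begin{theorem}[Homotopy theory of presentations]\label{thm:homotopy}
With the weak equivalences and the sharp maps, $\G$ is an $\infty$-category of fibrant objects whose trivial fibrations are the acyclic maps. With the weak equivalences and the cofibrations, it is an $\infty$-category of cofibrant objects.
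\end{theorem}

\section{The Associated \texorpdfstring{$\infty$}{Infinity}-Topos: Construction and Functoriality}\label{sec:construction}
The associated $\infty$-topos is the localization
\[
 \gamma:\G_P\longrightarrow\B[P]
\]
at the weak equivalences. Put $\nabla I=\gamma(I,\top)$.

\subsection{Dependent Products and Univalent Universes}
\begin{definition}[Elementary $\infty$-topos]\label{def:elementary}
An elementary $\infty$-topos is a locally cartesian closed $\infty$-category $\E$ with finite limits, finite colimits, and a subobject classifier, in which every map belongs to a closed universe. A \emph{closed universe} is a class $\M$ of maps with the following properties.
\begin{enumerate}
\item There is a family $\widetilde U\to U$ whose pullbacks induce equivalences $\Map(X,U)\simeq(\E_{/X})\core_{\M}$ for all $X$.
\item $\M$ contains the identities and is closed under composition, relative diagonals, finite colimits in slices, and dependent products of composable members.
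\end{enumerate}
\end{definition}
The first property is univalence. Such a category has a natural-number object~\cite{Rasekh21}. A \emph{cover} is a map that factors through no proper subobject of its codomain. Let $\M_\kappa$ consist of the maps of $\B[P]$ equivalent to the image of a sharp map that is levelwise relatively $\kappa$-compact.

\begin{theorem}[Tripos-to-topos construction over an $\infty$-topos]\label{thm:main}
Let $P$ be a tripos on an $\infty$-topos $\B$.
\begin{enumerate}
\item $\B[P]$ is an elementary $\infty$-topos.
\item For all sufficiently large inaccessible $\kappa$, the class $\M_\kappa$ is a closed universe, with classifier $U_\kappa$. It contains all monomorphisms, the map $\Omega\to1$, and the maps $U_{\kappa'}\to1$ for the smaller such $\kappa'$. These classes are increasing and exhaustive.
\item $\nabla$ preserves finite limits, $\Sub(\nabla I)\cong P(I)$ naturally in $I$, and every object is covered by a subobject of some $\nabla I$.
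\item $\B[P]_{\le0}$ is the category of $P$-valued partial equivalence relations and functional relations. In Example~\ref{ex:triposes}(b), it is the classical topos $\B_{\le0}[Q]$.
\end{enumerate}
\end{theorem}
A section of a family over $Y$ is represented by a map out of an acyclic resolution of $Y$. The dependent product classifies small resolutions together with such maps, and the universe classifies small sharp maps. The generic predicate is used to code existence predicates and to show that small resolutions suffice.

\subsection{Geometric Morphisms}
A geometric morphism of triposes on $\B$ is a pair of natural transformations of poset-valued functors $l:P\to Q$ and $r:Q\to P$, where $l\dashv r$ and $l$ preserves finite meets.

\begin{theorem}[Induced geometric morphisms]\label{thm:geometric}
Applying $l$ to existence predicates induces a left exact functor $\B[P]\to\B[Q]$ that commutes with $\nabla$ and has a right adjoint. If $lr=\id$, the right adjoint is fully faithful.
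\end{theorem}

\begin{corollary}[Sheafification]\label{cor:sheafification}
For every Lawvere--Tierney topology $j$ on $\B[P]_{\le0}$, the $j$-closed predicates form a tripos $P_j$, and $\B[P_j]$ is a left exact localization of $\B[P]$. On $\Sub(\nabla I)$ the localization acts by $j$-closure.
\end{corollary}
This is the case of Theorem~\ref{thm:geometric} in which $l$ is closure and $r$ is inclusion.

\section{Applications to Sheaves and Realizability}\label{sec:applications}
We first identify the construction for triposes of subobjects. We then use this identification to build realizability over any $\infty$-topos.

\subsection{Recovery of Grothendieck \texorpdfstring{$\infty$}{Infinity}-Toposes}
A functor is \emph{faithful} if it induces inclusions of components on mapping spaces.

\begin{theorem}[Recognition of hypersheaves]\label{thm:sheaves}
Let $A:\C\to\B$ be a faithful functor from a small $\infty$-category. Let $L:\PSh(\C)\to\X$ be a left exact localization onto a hypercomplete $\infty$-topos. Suppose that $\delta I=L\Map(A-,I)$ preserves coproducts. Then $P(I)=\Sub_\X(\delta I)$ is a tripos, and $\B[P]\simeq\X$.
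\end{theorem}

\begin{corollary}[Sheaves from triposes]\label{cor:sheaves}
\begin{enumerate}
\item $\B[\Sub]\simeq\B^\wedge$ for every $\infty$-topos $\B$.
\item Hypersheaves on any small ordinary site are of the form $\Spc[P]$. Hence every Grothendieck $1$-topos is the category of zero-types of some $\Spc[P]$.
\end{enumerate}
\end{corollary}

\subsection{Realizability over an Arbitrary Base}
Let $\pca$ be a partial combinatory algebra in $\B_{\le0}$, with global combinators. Its realizability tripos $P_\pca$ has the subobjects of $I\times\pca$ as predicates on $I$. The inequality $\varphi\le\psi$ means that
\[
 \exists e\,\forall i\,\forall a\in\varphi(i)\;(e\cdot a\in\psi(i))
\]
holds in $\B$. Taking supports gives a geometric morphism to $\Sub$, and hence a left exact localization $\Gamma:\B[P_\pca]\to\B^\wedge$. To restore the objects lost in hypercompletion, define
\[
 \RT_\infty(\B,\pca)=\B[P_\pca]\times_{\B^\wedge}\B.
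\]
This is the higher form of a pushout of toposes along inclusions~\cite{Johnstone02}.

\begin{theorem}[Realizability over an $\infty$-topos]\label{thm:real}
$\RT_\infty(\B,\pca)$ is an elementary $\infty$-topos. Its projection to $\B$ is left exact and has a fully faithful right adjoint. Its zero-types form the ordinary realizability topos of $\pca$ over $\B_{\le0}$.
\end{theorem}

\begin{corollary}[Church's thesis over every $\infty$-topos]\label{cor:church}
Every $\infty$-topos is a left exact localization of an elementary $\infty$-topos in which it holds internally that every function $N\to N$ is recursive. In particular, there is an elementary $\infty$-topos whose zero-types form Hyland's effective topos and which contains spectra as a full subcategory.
\end{corollary}

\appendix
\renewcommand{\theHsection}{appendix.\Alph{section}}
\section*{Overview of the Appendices}
\begin{itemize}
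\item \textit{Uniform homotopy theory (Section~\ref{sec:presentations}).}
Appendix~\ref{app:homotopy} develops induction and arithmetic in a tripos. It proves Theorems~\ref{thm:transfer} and~\ref{thm:homotopy} and records the facts about localization used later.
\item \textit{Representability (Section~\ref{sec:construction}).}
Appendix~\ref{app:represent} classifies small families and small resolutions. It derives dependent products, universes, and right adjoints, proving Theorems~\ref{thm:main} and~\ref{thm:geometric}.
\item \textit{Applications (Section~\ref{sec:applications}).}
Appendix~\ref{app:applications} proves Theorems~\ref{thm:sheaves} and~\ref{thm:real} and their corollaries.
\end{itemize}

\section{Uniform Reasoning and the Homotopy Theory of Presentations}\label{app:homotopy}
Fix $P$, $\mu$, and $\tau$ as in Definition~\ref{def:tripos}. The letter $C$ always denotes a $\mu$-compact object.

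Substitution in $P$ depends only on homotopy classes of maps. By (T1), a sequent may be proved after pullback along a pure map $q$, and $\exists_qq^*=\id$. By Frobenius, a sequent with hypothesis $[x\in J]$ may be proved after restriction to the summand $J$. By (T2), $P(\varnothing)$ is trivial, so $[x\in J]$ is false on the complement of $J$.

\subsection{Sizes, Induction, and Arithmetic}
A regular cardinal $\lambda>\mu$ is \emph{admissible} if $\theta^\mu<\lambda$ for all $\theta<\lambda$, the category of $\mu$-compact objects is essentially $\lambda$-small, and $\Sigma$ is $\lambda$-compact. All large inaccessibles, and all $(\theta^\mu)^+$ with $\theta$ large, are admissible.

We use the following standard size facts~\cite[\S5.4.2, \S6.1.6]{HTT}. For admissible $\lambda$, an object $I$ is $\lambda$-compact exactly when every space $\Map(C,I)$ is $\lambda$-small. We then call $I$ \emph{$\lambda$-small}. Such objects are closed under finite limits and $\lambda$-small colimits. A map is $\lambda$-small if its pullback to every $C$ is. These maps form a local class with a classifier $V_\lambda$, and likewise for levelwise $\lambda$-small maps of simplicial objects. If $\kappa>\lambda$ is inaccessible, these classifiers are $\kappa$-small, and $\kappa$-small objects are closed under countable and dependent products.

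A summand of a $\mu$-compact object is $\mu$-compact, so coproducts of pure maps are pure. Thus a decomposition $I=\coprod_sI_s$ has a pure \emph{standard cover}
\[
 \coprod_s\coprod_{[C\to I_s]}C\longrightarrow I.
\]
Its part over $I_s$ is $\lambda$-small if $I_s$ is.

\begin{lemma}[Labels and inductive definitions]\label{lem:labels}
Put $\Sigma_\lambda=(V_\lambda)^\Sigma$. There are predicates $\tau_\lambda\in P(\Sigma_\lambda)$, compatible with the inclusions $\Sigma_\lambda\subseteq\Sigma_{\lambda'}$, with the following property. If $I=\coprod_sI_s$, where $I_s$ is $\lambda_s$-small and $\lambda_s\le\lambda$, then every $\varphi\in P(I)$ equals $\ell^*\tau_\lambda$ for a map $\ell$ carrying $I_s$ into $\Sigma_{\lambda_s}$.

Moreover, an operator $\Theta$ on any $P(I)$ has a least fixed point if it is given by a first-order formula in which its argument occurs positively.
\end{lemma}
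\begin{proof}
The object $\Sigma_\lambda$ classifies $\lambda$-small maps $(q,\chi):J\to I\times\Sigma$. Let $\tau_\lambda$ be $\exists_q\chi^*\tau$ for the universal such map. Given $\varphi$, let $q$ be the standard cover, and use (T2) to choose $\chi$ with $q^*\varphi=\chi^*\tau$. Then $\varphi=\exists_q\chi^*\tau$, so the classifying map of $(q,\chi)$ works by Beck--Chevalley.

For the second assertion, take $I$ $\lambda$-small. For $s\in(\Sigma_\lambda)^I$ write $i\in s$ for $\tau_\lambda(s(i))$. Every predicate on $I$ is defined by a global $s$. The Knaster--Tarski argument therefore applies to $\forall s\,(\Theta(s)\subseteq s\to i\in s)$.
\qed\end{proof}

In realizability the next principle is realized by a fixed-point combinator~\cite{Krivine09}. Our proof follows the pattern of Yablo's paradox~\cite{Yablo93}.

\begin{lemma}[Well-founded induction]\label{lem:wf}
Let $<$ be a well-founded strict partial order on a set $I$, and let $Z\in P(I)$. If $\forall_{j<i}Z(j)\vdash Z(i)$, then $\vdash Z(i)$.
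\end{lemma}
\begin{proof}
Since $1$ is $\mu$-compact, $\tau$ induces a predicate on the set $\Sigma_0=\pi_0\Map(1,\Sigma)$ that is generic for predicates on sets. Choose functions $\mathrm{imp}:\Sigma_0^2\to\Sigma_0$ and $\mathrm{all}:2^{\Sigma_0}\to\Sigma_0$ classifying $\tau(a)\to\tau(b)$ and $\forall_{a\in s}\tau(a)$.

Surjections $q$ of sets split, so $\forall_qq^*=\id$. Hence $i\mapsto\mathrm{all}\{h(j):j<i\}$ classifies $\forall_{j<i}\tau(h(j))$ for every $h:I\to\Sigma_0$. Let $z$ classify $Z$, and define by external recursion
\[
 d(i)=\mathrm{all}\{\mathrm{imp}(d(j),z(j)):j<i\}.
\]
The predicate $D=d^*\tau$ satisfies $D(i)\dashv\vdash\forall_{j<i}(D(j)\to Z(j))$. Transitivity of $<$ gives $D(i)\vdash\forall_{j<i}D(j)$. Therefore $D(i)\vdash\forall_{j<i}Z(j)\vdash Z(i)$. This proves $\vdash D\to Z$, then $\vdash D$, and finally $\vdash Z$.
\qed\end{proof}

\begin{lemma}[Arithmetic]\label{lem:arith}
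\begin{enumerate}
\item If $f$ is total recursive, then $\nat(n_1)\wedge\dots\wedge\nat(n_k)\vdash\nat(f(n_1,\dots,n_k))$.
\item If $S\subseteq\NN$ is recursive, then $\nat(n)\vdash[n\in S]\vee[n\notin S]$.
\item For sequences $s$ of variable length $m$, we have $\nat(m)\wedge\forall_{i<m}(\nat(i)\to\nat(s_i))\vdash\nat(s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Minimality of $\nat$ gives induction, and parameters are handled by quantifying them in the induction formula. This proves (1) for primitive recursive $f$, and (2) for $S=\{0\}$.

Let $f(n)$ be the least zero of a primitive recursive $g(n,-)$, assumed to exist for all $n$. Order the set $\{(n,k):k\le f(n)\}$ by $(n,k')<(n,k)$ when $k'>k$. Apply Lemma~\ref{lem:wf} to $\nat(n)\wedge\nat(k)\to\nat(f(n))$. If $g(n,k)=0$, then $k=f(n)$. Otherwise use the hypothesis at $(n,k+1)$. Kleene's normal form now gives (1), and characteristic functions give (2). Part (3) follows by induction on the length of a prefix of $s$.
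\qed\end{proof}
From now on we apply recursive functions and make recursive case distinctions freely on numbers satisfying $\nat$. For example, if $v_0,\dots,v_{m-1}$ are the nondegenerate points of a shape $K$, then~\eqref{eq:exists} is equivalent to
\begin{equation}\label{eq:finite}
 \nat(K)\wedge\forall_{i<m}\bigl(\nat(i)\to\ex(x(v_i))\bigr).
\end{equation}

\subsection{The Transfer Theorem}
\begin{proof}[of Theorem~\ref{thm:transfer}]
\emph{Fibrancy.}
The injective model structure on $(\DD\times\Delta^{op})$-diagrams of simplicial sets is the Reedy structure~\cite{BR13}. It has a recursive family of generating trivial cofibrations $K\to L$ between shapes. Every $X:\DD\to\G$ satisfies these one-legged cones. Indeed, $X(L)\to X(K)$ is an equivalence. Each point $v$ of $L$ is joined by a path to a point $v'$ of $K$, found by search, and $y(v)\simeq y(v')$. We may therefore add these cones to $\mathsf H$.

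\emph{The tree.}
For a cone $c$ of $\mathsf H'$, build a recursive tree whose nodes are chains of monomorphisms $K_c=K^0\to\dots\to K^r$. A node is \emph{closed} if, for some $s\le r$, a pair $(j,g)$ with code at most $r$ consists of a leg index and a map $g:L_{c,j}\to K^s$ under $K_c$. Closed nodes have no children.

A \emph{task} is a triple $(s,h,a)$ consisting of a stage $s$, a cone $h$ of $\mathsf H$, and a map $a:K_h\to K^s$. Fix a recursive list of all triples of numbers in which each occurs infinitely often. Consider a nonclosed node of depth $r$. If the $r$th triple codes a task with $s\le r$, its children append the pushouts $K^r\amalg_{K_h}L_{h,i}$, one for each leg. Otherwise its only child repeats $K^r$.

Suppose there is an infinite branch, with union $K^\infty$. Every task is eventually treated, so $K^\infty$ is injectively fibrant and satisfies $\mathsf H$ as a diagram of simplicial spaces. It then satisfies $\mathsf H'$. Thus $K_c\to K^\infty$ extends over some $L_{c,j}$, and by fibrancy it extends strictly. The extension lands in a finite stage, so the branch contains a closed node. This is a contradiction. The forest of all these trees is therefore well founded.

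\emph{Induction.}
Let $X$ satisfy $\mathsf H$. For a node $t$ over $c$ with last shape $K^t$, let $Z(t)$ say: if $\nat(t)$, then for every existing $x\in X(K^t)$, the restriction $x|_{K_c}$ has an existing extension over a leg $j$ with $\nat(j)$.

Assume $Z$ for all descendants of $t$, together with $\nat(t)$ and $\ex(x)$. If $t$ is closed, compute $(j,g)$ from $t$ and take $g^*x$. If $t$ treats a task, then $a^*x$ exists, and $\mathsf H$ gives an existing extension $y$ over a leg $i$ with $\nat(i)$. For the corresponding child $t'$,
\[
 X(K^{t'})\simeq X(K^t)\times_{X(K_h)}X(L_{h,i}).
\]
So $x$ and $y$ define an element of $X(K^{t'})$. It exists, because each point of $K^{t'}$ comes decidably from $K^t$ or from $L_{h,i}$. Now apply $Z(t')$. The remaining case is immediate. Lemma~\ref{lem:wf} gives $\vdash Z$, and restriction to the roots is $\mathsf H'$.
\qed\end{proof}

\begin{remark}[Subdiagrams and parameters]\label{rem:parameters}
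A finite conjunction of effective conditions is effective. A condition on a subdiagram indexed by $\DD'\subseteq\DD$ gives one on $\DD$ by left Kan extension of shapes. In all our uses, each set $\{d'\in\DD':d'\le d\}$ is empty or has a greatest element. The extension then just repeats entries or inserts $\varnothing$, and it changes neither $X(K)$ nor its existence predicate.

The theorem also holds with a parameter $k$ ranging over a set, when the existence predicates are given on the coproduct over $k$. A condition then has a truth value depending on $k$, and the same proof shows that the value of $\mathsf H$ entails that of $\mathsf H'$.
\end{remark}

\subsection{Sharp Maps and Cofibrations}
We begin with the constructions available in $\G$. Finite limits are computed on underlying objects, taking the conjunction of the existence predicates. For $\rho\in P(T_*)$, let $T_\rho$ be $T$ with the predicate
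\[
 \ex(t)\wedge\forall\alpha\,(\nat(\alpha)\to\rho(t\alpha)).
\]
A map $g:S\to T$ factors through $T_\rho$ exactly when $\ex(s)\vdash\rho(gs)$. We call this \emph{cutting} $T$ by $\rho$.

It follows that $\G$ is locally cartesian closed. For $Z\to Y\to X$, give the underlying dependent product the predicate pulled back from $X$, and cut it by $\forall y\,(\ex(y)\to\ex(\mathrm{ev}(w,y)))$.

Conditions (2)--(4) of Definition~\ref{def:classes} are \emph{fibrewise}. For a map to $X$, each has the form $\ex(x)\vdash\rho(x)$, where $\rho(x)$ says that the existing problems over the simplex $x$ have existing solutions. On existing simplices, $\rho$ commutes with base change by Beck--Chevalley. These classes are therefore stable under pullback. They also descend along any $g:T\to X$ with $\ex_X\le\exists_g\ex_T$.

Let $A\to A'$ be a cofibration, with $A'_*=A_*\amalg D$, and let $A\to B$ be any map. The underlying pushout has $B'_*=B_*\amalg D$. Give it the join of the direct images of $\ex_B$ and $\ex_{A'}|_D$. Decidability of $A$ shows that $A'\to B'$ preserves existence. It follows that $B'$ is a presentation, that it is the pushout in $\G$, and that $B\to B'$ is a cofibration. Cofibrations compose, and every $\varnothing\to X$ is one.

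\begin{lemma}[Levelwise and recursive conditions]\label{lem:levelwise}
\begin{enumerate}
\item Equivalences, pullback squares, constant presentations, and pushouts along cofibrations in $\G$ satisfy effective conditions which, for simplicial spaces, imply being an equivalence, a pullback, constant, and a pushout, respectively.
\item Regard a recursive diagram of simplicial sets as a diagram in $\G$, with existence predicate $\nat$. It satisfies every effective condition that it satisfies as a diagram of simplicial spaces.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a monomorphism $K\to L$ of shapes, consider the one-legged cones
\[
 K\times\Delta^k\cup L\times\partial\Delta^k\longrightarrow L\times\Delta^k,
\]
with $\Delta^k$ in the space direction. They fill spheres in the fibres of $X(L)\to X(K)$. For $k\ge1$ they add no points, and they hold when that map is monic in $\B$. For $k=0$ they hold when it is an equivalence reflecting existence. Apply this to the levels of a map, to the levelwise comparison with a pullback, and to $X_n\to X_0$. This gives the first three conditions.

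For the pushout above, take the pullback condition and the cones with $k\ge1$ for $B_n\to B'_n$. Add the cones with $k\ge0$ for $A'_n\to B'_n$, each with a second leg that lifts the given simplex of $B'$ to $B$. These hold because an existing simplex of $B'$ lies in $B$ or in $D$. For spaces, they say that $B_n$ is a summand of $B'_n$ with preimage $A_n$, and that $A'_n\to B'_n$ is an equivalence over its complement. The square is then a pushout.

(2) Here $X(K)$ is a recursive set, and $\ex(x)\dashv\vdash\nat(x)$ by~\eqref{eq:finite} and Lemma~\ref{lem:arith}. A leg and an extension are found by a terminating search.
\qed\end{proof}

We cite two facts about simplicial objects in a hypercomplete $\infty$-topos~\cite[\S A.5]{SAG}; for spaces see also~\cite{MazelGee14}. A map is a Kan fibration, or a trivial Kan fibration, if its relative horn maps, or its relative boundary maps, are effective epimorphisms.
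\begin{enumerate}
\item[(K1)] Realization preserves every pullback of a Kan fibration.
\item[(K2)] The trivial Kan fibrations are exactly the Kan fibrations whose realization is an equivalence.
\end{enumerate}
For $w:A\to B$ put $\Cyl(w)=(A\times\Delta^1)\amalg_{A\times\{1\}}B$.

\begin{lemma}[Calculus of presentations]\label{lem:calculus}
The following hold in $\G$.
\begin{enumerate}
\item Weak equivalences contain the equivalences and satisfy two-out-of-six.
\item The acyclic maps are the sharp weak equivalences. A sharp map satisfying the acyclicity cones with $n=0$ is acyclic. A Kan fibration is trivial exactly when it is a weak equivalence.
\item Sharp maps compose. They include Kan fibrations and all maps to constant presentations. Weak equivalences are stable under pullback along sharp maps.
\item In a pushout along a cofibration, the cobase change of either given map is a weak equivalence if that map is.
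\item $T\times\Delta^1\to T$ is acyclic. If $w:A\to B$ is a weak equivalence between sharp objects over $T$, then $\Cyl(w)\to T\times\Delta^1$ is sharp, its ends are $A$ and $B$, and $\Cyl(w)\to B\times\Delta^1$ is a weak equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
We first interpret Definition~\ref{def:classes} for simplicial spaces. Represent $Y\to X$ by an injectively fibrant arrow, which is the filtered union of its finite subdiagrams.

If the weak equivalence condition holds, then every square from $S^{k-1}\to D^k$ to $|Y|\to|X|$ factors through a fillable map of shapes. So $|Y|\simeq|X|$. Conversely, suppose $|Y|\simeq|X|$. For a map from a shape $K$, a filler then exists, and by compactness it exists in a finite subdiagram $L'$. The mapping cylinder of $K\to L'$ in the space direction is a leg. The same argument applies over each simplex $x:\Delta^n\to X$. Sharpness means that all maps $|(x^*Y)_i|\to|x^*Y|$ are equivalences, and acyclicity means that all $|x^*Y|$ are contractible.

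If $Y\to X$ is sharp, then $x\mapsto|x^*Y|$ inverts all maps between simplices of $X$, and its colimit is $|Y|$. By descent, $|x^*Y|$ is the fibre of $|Y|\to|X|$ at $x$. Thus the sharp maps of simplicial spaces are those all of whose pullbacks are preserved by realization. Together with (K1) and (K2), this proves (1)--(4) for simplicial spaces. By Lemma~\ref{lem:levelwise}(1), each follows in $\G$ from an implication between effective conditions, so Theorem~\ref{thm:transfer} applies.

For (5), $\Delta^1\to1$ is acyclic by Lemma~\ref{lem:levelwise}(2), and so are its pullbacks. Next consider a map of composable pairs from $A\to B\to T$ to $A'\to B'\to T'$. Assume that $A\to T$, $B\to T$, and $A'\to T'$ are sharp, that $A\to B$ is a weak equivalence, and that $B'=A'\amalg_AB$.

For simplicial spaces and a simplex $x$ of $T'$, the map $x^*A\to x^*B$ is a weak equivalence. So is its pushout $x^*A'\to x^*B'$. Hence $B'\to T'$ is sharp. Transfer this implication, and take $A'=A\times\Delta^1$ and $T'=T\times\Delta^1$. The last assertion follows from (4) and two-out-of-three.
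\qed\end{proof}

\begin{lemma}[Factorization]\label{lem:factor}
Every map $X\to Y$ factors as a weak equivalence $X\to R$ followed by a Kan fibration.
\end{lemma}
\begin{proof}
On underlying objects put $R^0=X$ and
\[
 H^k_{n,i}=R^k(\Lambda^n_i)\times_{Y(\Lambda^n_i)}Y_n.
\]
Obtain $R^{k+1}$ by attaching $\coprod_{n,i}H^k_{n,i}\times\Delta^n$ along $\coprod_{n,i}H^k_{n,i}\times\Lambda^n_i$, and let $R$ be the union. Then $R_*$ is the coproduct of $X_*$ and of copies of the $H^k_{n,i}$, indexed by the simplices $\alpha$ of $\Delta^n$ outside the horn.

By Lemma~\ref{lem:labels}, there is a predicate $\ex_R$ equal to the disjunction of two clauses. The first says that the simplex is an existing simplex of $X$. The second says that it is $[h,\alpha]$, where $\nat(k,n,i,\alpha)$ holds and the horn problem $h$ exists with respect to $\ex_R$ and $\ex_Y$.

For an operator $\beta$, the simplex $[h,\alpha]\beta$ is decidably either $[h,\alpha\beta]$ or a simplex of the horn $h$. So $R$ is a presentation over $Y$. The stage of an existing simplex satisfies $\nat$. By Lemma~\ref{lem:arith}(3), every existing map from a shape lies in some $R^k$ with $\nat(k)$. In particular $R\to Y$ is a Kan fibration.

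The map $\coprod_{n,i}\Lambda^n_i\to\coprod_{n,i}\Delta^n$ is a weak equivalence by Lemma~\ref{lem:levelwise}(2). The attaching cofibration at stage $k$ is its base change along the sharp map $\coprod_{n,i}H^k_{n,i}\to\coprod_{n,i}1$ of constant presentations. Apply Lemma~\ref{lem:calculus}(3) and (4) with parameter $k$, as in Remark~\ref{rem:parameters}. Then $\nat(k)$ entails that $R^k\to R^{k+1}$ is a weak equivalence. By induction it entails the same for $X\to R^k$. Every existing problem for $X\to R$ lies in such a stage, and is solved there.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:homotopy}]
An $\infty$-category of fibrant objects has a terminal object, weak equivalences satisfying two-out-of-three, and fibrations. The fibrations include equivalences and terminal maps and are closed under composition and pullback. Trivial fibrations are stable under pullback, and every map is a weak equivalence followed by a fibration~\cite[\S\S7.4--7.5]{Cisinski19}. Lemmas~\ref{lem:calculus} and~\ref{lem:factor} give these axioms. The dual axioms follow from Lemma~\ref{lem:calculus}(4) and (5) and the factorization $A\to\Cyl(w)\to B$.
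\qed\end{proof}

\subsection{Mapping Spaces in the Localization}\label{app:localization}
Put $\E=\B[P]$. Write $\G(X)\subseteq\G_{/X}$ for the sharp objects over $X$, again an $\infty$-category of fibrant objects. We use the following results.
\begin{enumerate}
\item[(L1)] The localization of an $\infty$-category of fibrant objects has finite limits. The localization functor preserves the terminal object and pullbacks of fibrations. Every weak equivalence is a section of a trivial fibration followed by a trivial fibration~\cite[\S\S7.4--7.5]{Cisinski19}.
\item[(L2)] The localizations of $\G_{/X}$ and $\G(X)$ at weak equivalences are both $\E_{/\gamma X}$~\cite[\S\S7.5--7.6]{Cisinski19}.
\item[(L3)] Let $H$ be a class of maps containing the equivalences and closed under composition and pullback. In the localization at $H$, the space of maps from $T$ to $Y$ is $\colim_{S\to T}\Map(S,Y)$. The colimit is indexed by the opposite of the full subcategory of the slice over $T$ on the members of $H$~\cite[\S7.2]{Cisinski19},~\cite{Nuiten16}.
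\end{enumerate}
By (L1) and its dual, $\E$ has finite limits and colimits. By (L1), base change preserves weak equivalences between sharp objects. Also, (L3) with $H$ the acyclic maps computes mapping spaces in the localizations of $\G$ and $\G(X)$.

For a presheaf $M$ on $\G_{/X}$, put
\[
 M^+(T)=\colim_{S\to T\ \mathrm{acyclic}}M(S).
\]
This is the reflection of $M$ into presheaves that invert acyclic maps. For representables that is (L3), and both constructions preserve colimits. Call a map inverted by $(-)^+$ a \emph{local equivalence}. By universality of colimits, a map is a local equivalence if all its base changes to representables are. In particular $M\times\Delta^1\to M$ is one, so $\Delta^1$-homotopic maps become homotopic after applying $(-)^+$.

\begin{lemma}[Saturation and cores]\label{lem:core}
A map inverted by $\gamma$ is a weak equivalence. The classifying space of the subcategory $w\G(X)$ of weak equivalences is $(\E_{/\gamma X})\core$.
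\end{lemma}
\begin{proof}
Let $\gamma f$ be invertible, and represent its inverse by a span $(w,g)$. By (L3), $(w,fg)$ is joined to the identity span by a zigzag. So $fg$ is a weak equivalence by two-out-of-three. Applying this to $g$ gives $h$ with $gh$ a weak equivalence. Now use two-out-of-six.

The fibre of $|w\G(X)|\to(\E_{/\gamma X})\core$ over $\gamma B$ is the colimit, over $w\G(X)^{op}$, of the presheaf of equivalences $\gamma(-)\simeq\gamma B$. Acyclic maps are closed under pullback in $w\G(X)$. By (L3) and the first assertion, this presheaf is the reflection of the presheaf on $w\G(X)$ represented by $B$. Reflection does not change colimits, so the fibre is contractible.
\qed\end{proof}

\section{Small Resolutions and Representability}\label{app:represent}
This appendix proves Theorems~\ref{thm:main} and~\ref{thm:geometric}.

\subsection{Small Families and Their Atlas}
A \emph{gauge} on a presentation $X$ is a decomposition $X=\coprod_sX_s$ of its underlying simplicial object, with an admissible cardinal $\lambda_s$ for each $s$. A single cardinal suffices everywhere except in the size estimate for dependent products. In this subsection and the next, fix a gauge and work in $\G_{/X}$.

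A map is \emph{small} if it is levelwise $\lambda_s$-small over each $X_s$. An object is \emph{split} if its underlying object is a coproduct of pieces, each lying over some $X_s$ and levelwise $\lambda_s$-small. The domain of a small map to a split object is split.

Call $W\to T$ \emph{strongly acyclic} if it has the following property. For every small map $u:S\to S'$ over $T$ with $S'$ split, each map $S\to W$ over $T$ extends to $\Cyl(u)$ over $T$.

\begin{lemma}[Acyclicity criterion]\label{lem:strong}
Strongly acyclic maps are acyclic.
\end{lemma}
\begin{proof}
Decompose the object of acyclicity problems for $W\to T$ according to $s$ and to the cone $c=(F_c\to\Delta^{n_c})$. Take its standard cover $\coprod_aC_a$, and let $\theta$ be the pullback of $\nat(c)\wedge\ex(x)$. Put
\[
 S=\coprod_aC_a\times F_{c(a)},\qquad S'=\coprod_aC_a\times\Delta^{n_{c(a)}}.
\]
Give each the direct image of $\theta\wedge\nat(v)$ along the map from $\coprod_{a,v}C_a$, where $v$ ranges over points. The problems define a small map $u:S\to S'$ over $T$ and a map $S\to W$. Extend the latter to $\Cyl(u)$.

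The underlying object of $\Cyl(u)$ is $\coprod_aC_a\times G_{c(a)}$, where $G_c$ is the mapping cylinder of $F_c\to\Delta^{n_c}$. Since $|G_c|$ is contractible, $F_c\to G_c$ is a leg, and its index is recursive in $c$. Under $\theta$, each point of $G_c$ satisfying $\nat$ gives an existing simplex of $\Cyl(u)$. This proves the required sequent on the standard cover, which suffices by (T1).
\qed\end{proof}

An \emph{atlas} of a presheaf $M$ is a map $W\to M$ from a representable whose base change to each representable $S$ is represented by a strongly acyclic map to $S$. An atlas is a local equivalence.

\begin{lemma}[Representability]\label{lem:represent}
Let $M$ have an atlas $W$, and let $\F$ be a presheaf on $\E_{/\gamma X}$. If $M^+\simeq\gamma^*\F$, then $\gamma W$ represents $\F$.
\end{lemma}
\begin{proof}
Left Kan extension $\gamma_!$ inverts local equivalences, and $\gamma_!\gamma^*\simeq\id$ by (L2). Apply it to $W\to M\to M^+$.
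\qed\end{proof}

\begin{lemma}[Atlas of small families]\label{lem:atlas}
Let $\Sm(T)$ be the space of small maps to $T$. This presheaf has an atlas $U$ with the following property.
\begin{enumerate}
\item[$(*)$] If $S_0\to S$ is a cofibration and $S$ is split, then any lift to $U$ of a map $S\to\Sm$, given on $S_0$, extends to $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{labelling} of an underlying small map $A\to T$ is an arbitrary map $\ell$ from $A_*$ that takes values in $\Sigma_{\lambda_s}$ over $X_s$. Write $\tau\ell$ for the predicate it defines by Lemma~\ref{lem:labels}. A labelling is the same as a simplicial map to the cofree simplicial objects on the $\Sigma_{\lambda_s}$. Labelled small maps are therefore classified by a simplicial object over $X$, obtained by a dependent product along the universal small map.

Give this object the predicate pulled back from $X$, and cut it by
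\[
 \forall a\,\forall\beta\,\bigl(\nat(\beta)\wedge\tau\ell(a)\to\tau\ell(a\beta)\bigr).
\]
Call the result $U$. A map $T\to U$ is a labelled small map for which $\ex_T\wedge\tau\ell$ is an existence predicate. This defines $U\to\Sm$. Its base change along a family $A\to T$ is represented by the object of labellings of $A$, cut by $\forall a\,(\ex_A(a)\leftrightarrow\tau\ell(a))$.

For $(*)$, let $A\to S$ be the given family. Since $A$ is split, Lemma~\ref{lem:labels} gives a labelling defining $\ex_A$. Use it over the complement of $S_0$, and use the given labelling over $S_0$. Existing simplices of $S$ lie decidably in one of these summands, so the combined labelling satisfies $\ex_S\wedge\tau\ell=\ex_A$. Applying $(*)$ to $S\to\Cyl(u)$ proves that the base changes are strongly acyclic.
\qed\end{proof}

\subsection{Small Resolutions}
\begin{lemma}[L\"owenheim--Skolem]\label{lem:skolem}
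Let $R\to Z\to Y$ be given, with $Y$ split, $R\to Y$ small, and $Z\to Y$ acyclic. Then $R\to Z$ factors through some $R'$ that is small and acyclic over $Y$.
\end{lemma}
\begin{proof}
For a map $Q\to Y$, write $Q(c)$ for the object of problems of an acyclicity cone $c$. Write $Q(c,j)$ for the object of solutions over its leg $F_c\to G_{c,j}$. Take the standard cover of $\coprod_{c,j}Z(c,j)$, decomposed also by the pieces of $Y$. By (T2), the pullback of $\nat(c)\wedge\nat(j)\wedge\ex(z)$ is classified by a map to $\Sigma$. Thus each $z:C\to Z(c,j)$ over a piece has a \emph{colour} in $\pi_0\Map(C,\Sigma)$.

Over each piece, construct a continuous chain $(R_\xi)_{\xi<\mu}$ of simplicial objects over $Z$, beginning with $R$. At a successor stage, consider every $c$, $j$, homotopy class $p:C\to R_\xi(c)$, and colour. If the image of $p$ in $Z(c)$ has a solution in $Z(c,j)$ of that colour, choose one. Use it to attach $C\times G_{c,j}$ along $C\times F_c\to R_\xi$. There are fewer than $\lambda_s$ such data, so the colimit $R'$ is small. Give $R'$ the predicate pulled back from $Z$.

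An existing problem $p$ for $R'$ has an existing solution $z$ in $Z$. We must deduce that it has an existing solution in $R'$. By (T1) we may pass to the standard cover of the object of pairs $(p,z)$. On each summand $C$, the problem $p$ factors through a stage, by $\mu$-compactness. It therefore has a solution $y:C\to R'(c,j)$ whose image in $Z$ has the same colour as $z$.

On the coproduct of all these summands, the predicates $\nat(c)\wedge\nat(j)\wedge\ex(y)$ and $\nat(c)\wedge\nat(j)\wedge\ex(z)$ are pullbacks of $\tau$ along homotopic maps. They are equal, so $y$ is the required witness.
\qed\end{proof}

Let $Y\to T$ be small and let $Q\to Y$ be any map. For $S\to T$, let $\Res_Q(S)$ be the space of small maps $R\to S$ together with a map $R\to Q$ over $T$ for which $R\to Y_S=Y\times_TS$ is acyclic.

\begin{proposition}[The object of small resolutions]\label{prop:res}
The presheaf $\Res_Q$ on $\G_{/T}$ has an atlas $W_Q$. If $Q\to Y$ is acyclic, then $W_Q\to T$ is strongly acyclic, and hence $\Res_Q^+$ is terminal.
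\end{proposition}
\begin{proof}
Put $W_Q=\Res_Q\times_{\Sm}U$. To represent it, form the object of maps from the universal family over $T\times_XU$ to $Q$, using dependent products in $\G$. Then cut it by $\forall y\,(\ex(y)\to\rho(y))$, where $\rho$ is the fibrewise predicate for acyclicity. As a base change of $U\to\Sm$, it is an atlas satisfying $(*)$.

Suppose $Q\to Y$ is acyclic. Let $u:S\to S'$ be small over $T$ with $S'$ split, and let $S\to W_Q$ lie over $R\in\Res_Q(S)$. Apply Lemma~\ref{lem:skolem} to $R\to Q_{S'}\to Y_{S'}$. This gives $R'\in\Res_Q(S')$ and a map $w:R\to u^*R'$ over $Q_S$.

Both objects are acyclic over $Y_S$, so $w$ is a weak equivalence. By Lemma~\ref{lem:calculus}(5), $\Cyl(w)$ is an element of $\Res_Q(S\times\Delta^1)$ with ends $R$ and $u^*R'$. Use $(*)$ first to lift $R'$ to $W_Q$, and then to lift the cylinder relative to both ends. These lifts glue to the required map $\Cyl(u)\to W_Q$.
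\qed\end{proof}

\subsection{Dependent Products and Univalence}
\begin{proposition}[Dependent products]\label{prop:pi}
Let $Z\to Y\to X$ be sharp maps, and choose a gauge on $X$ for which $Y\to X$ is small. Then $\gamma W_Z\to\gamma X$ is their dependent product in $\E$. Consequently $\E$ is locally cartesian closed.
\end{proposition}
\begin{proof}
Let $\F$ be the presheaf on $\E_{/\gamma X}$ that the dependent product should represent. By (L1)--(L3), for $T\in\G_{/X}$ the space $\F(\gamma T)$ is the classifying space of the category of maps $Q\to Z_T$ with $Q\to Y_T$ acyclic. An element of $\Res_Z(T)$ is such a span. Inverting its acyclic leg gives a map $\Res_Z\to\gamma^*\F$.

The space $\Res_Z^+(T)$ is the classifying space of the category of pairs consisting of an acyclic $S\to T$ and $R\in\Res_Z(S)$. Its map to $\F(\gamma T)$ is induced by the functor $\Phi(S,R)=(R\to Z_T)$.

An object of the comma category $\Phi/Q$ is an acyclic $S\to T$ with an element of $\Res_Q(S)$, since the map to $Z$ is determined by the map to $Q$. Thus $|\Phi/Q|=\Res_Q^+(T)$, which is contractible by Proposition~\ref{prop:res}. Quillen's Theorem A~\cite[Theorem 4.1.3.1]{HTT} gives $\Res_Z^+\simeq\gamma^*\F$, and Lemma~\ref{lem:represent} applies. By (L2), every composable pair in $\E$ is represented by sharp maps.
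\qed\end{proof}

Now take $X=1$ with the constant gauge $\lambda$. Let $\Fam_\lambda\subseteq\Sm$ be the presheaf of small sharp maps. Cutting $U$ by the fibrewise predicate for sharpness gives an atlas $U_\lambda\to\Fam_\lambda$. We also write $U_\lambda$ for its image in $\E$.

\begin{proposition}[Univalence]\label{prop:univalence}
For every admissible $\lambda$, pullback of the family over $U_\lambda$ induces equivalences $\Map_\E(T,U_\lambda)\simeq(\E_{/T})\core_{\M_\lambda}$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:core}, the map to $(\E_{/T})\core$ is
\begin{equation}\label{eq:classify}
 \Fam_\lambda^+(T)\longrightarrow|w\G(T)|.
\end{equation}
It is induced by the functor $\Phi$ that sends an acyclic $S\to T$ and a small sharp $A\to S$ to the composite $A\to T$.

For $B\in\G(T)$, define a presheaf $M_B$ on $\G_{/T}$. Its value at $S$ is the space of small sharp maps $A\to S$ with a weak equivalence $A\to B_S$ over $S$. Then $|\Phi/B|=M_B^+(T)$.

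\emph{Invariance.}
Let $B'\to B$ be acyclic, inducing $f:M_{B'}\to M_B$. Let $N(S)$ be the space of pairs $A\in M_B(S)$ and $R\in\Res_Q(S)$, where $Q=A\times_BB'\to A$. The projection $p:N\to M_B$ is a local equivalence, by Proposition~\ref{prop:res} applied to each base change.

Define $q:N\to M_{B'}$ by $q(A,R)=R$, and $i:M_{B'}\to N$ by $i(A)=(A,A)$. Then $qi=\id$ and $pi=f$. The cylinder of $R\to A$ commutes with base change, so Lemma~\ref{lem:calculus}(5) makes it a $\Delta^1$-homotopy from $fq$ to $p$. Hence $q^+(p^+)^{-1}$ is inverse to $f^+$.

By the factorization in (L1), $B\mapsto M_B^+(T)$ therefore inverts all weak equivalences. Its colimit over $w\G(T)$ is $\Fam_\lambda^+(T)$. By Quillen's Theorem B, that is, by descent for this colimit, $M_B^+(T)$ is the fibre of~\eqref{eq:classify} over $B$.

\emph{Contractibility.}
If $B\to T$ is small, then $(B,\id)$ is a global element of $M_B$. The cylinder of $A\to B_S$ is a $\Delta^1$-homotopy from the identity of $M_B$ to this element, so $M_B^+$ is terminal.

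In general, if $M_B^+(T)$ is nonempty, there are an acyclic $S\to T$ and $A\in M_B(S)$. Then
\[
 M_B^+(T)\simeq M_{B_S}^+(S)\simeq M_A^+(S)\simeq1.
\]
So~\eqref{eq:classify} is an inclusion of components. Its image consists of the pullbacks of the family over $U_\lambda$, and these are exactly the members of $\M_\lambda$.
\qed\end{proof}

\subsection{Subobjects and Closure of the Universes}
A \emph{test object} is a constant presentation $(\coprod_sC_s,\varphi)$. Covers in $\E$ compose. They are stable under pullback, since pullback of subobjects has a right adjoint.

\begin{lemma}[Subobjects and covers]\label{lem:sub}
\begin{enumerate}
\item The subobjects of $\gamma(I,\varphi)$ correspond, as an ordered set, to the predicates $\psi\le\varphi$.
\item Every object of $\E$ is covered by a test object.
\item A map belongs to $\M_\lambda$ if its pullback along a cover does.
\end{enumerate}
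\end{lemma}
\begin{proof}
(1) Put $T=(I,\varphi)$. The map $(I,\psi)\to T$ is a sharp monomorphism, so it is monic in $\E$. Conversely, represent a subobject by $A\to T$, and let $\psi$ be the direct image of $\ex$ along $A_0\to I$. The projection $A\times_TA\to A$ is sharp and inverted by $\gamma$, hence acyclic by Lemma~\ref{lem:core}. It is the pullback of $A\to(I,\psi)$ along itself. That map is surjective on existing simplices, by degeneracies. Since acyclicity descends, $A\to(I,\psi)$ is acyclic.

If $(I,\psi)\le(I,\psi')$ in $\E$, then $(I,\psi\wedge\psi')\to(I,\psi)$ is acyclic. The cone $\varnothing\to\Delta^0$ gives $\psi\le\psi'$.

(2) Consider the map $(X_0,\ex)\to X$ given by degeneracies. Suppose it factors through a subobject, represented by a sharp $A\to X$. Then the pullback of $A$ to $(X_0,\ex)$ is acyclic. So $A\to X$ satisfies the acyclicity cones with $n=0$, and it is acyclic by Lemma~\ref{lem:calculus}(2). Hence $(X_0,\ex)\to X$ is a cover. The standard cover of $X_0$ gives a further cover by (1) and (T1).

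(3) The given map belongs to some $\M_{\lambda'}$ with $\lambda'\ge\lambda$. By Proposition~\ref{prop:univalence}, $U_\lambda\to U_{\lambda'}$ is monic. Its pullback along the classifying map is a subobject through which the cover factors, so it is the whole base.
\qed\end{proof}

\begin{lemma}[Closure]\label{lem:closure}
If $\kappa$ is inaccessible and greater than the least admissible cardinal, then $\M_\kappa$ is a closed universe.
\end{lemma}
\begin{proof}
All the operations commute with base change. By Lemma~\ref{lem:sub}, it suffices to check them over a test object $T=(\coprod_sC_s,\varphi)$. Every map to $T$ is sharp. Let $\E_\kappa(T)\subseteq\E_{/T}$ be the full subcategory of objects represented by $\kappa$-small maps $A\to T$. Such an $A$ is split for the constant gauge $\kappa$. By Lemma~\ref{lem:skolem} with $R=\varnothing$, every span out of $A$ can be refined to a span with $\kappa$-small apex.

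We claim that, for $A\in\E_\kappa(T)$, a map $B\to A$ belongs to $\M_\kappa$ exactly when $B\in\E_\kappa(T)$. If it belongs to $\M_\kappa$, represent its classifying map by a span $A\leftarrow R\to U_\kappa$ with $R$ small, and pull back the universal family. Conversely, represent the map by a span with small apex $R$, and factor $R\to A$ by Lemma~\ref{lem:factor}. That construction uses only finite limits and countable colimits, separately over each $C_s$. It therefore produces a $\kappa$-small sharp map.

The claim gives closure under composition. The category $\E_\kappa(T)$ has finite products, so the claim also gives identities and relative diagonals. Two maps with a common source are represented by $B\leftarrow R\to B'$ with $R$ small, after a common refinement. Their double mapping cylinder is small and represents their pushout. The initial object is small as well.

For dependent products, represent the pair by small sharp maps $Z\to Y\to T$. For each $s$, choose an admissible $\lambda_s<\kappa$ such that the part $Y_s$ over $C_s$ is $\lambda_s$-small. Apply Proposition~\ref{prop:pi} with this gauge. The part of $W_Z$ over $C_s$ is built from $C_s$, $Z_s$, $\Sigma_{\lambda_s}$, and the universal $\lambda_s$-small map, using finite limits, countable products, and dependent products. It is therefore $\kappa$-small.
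\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
We have finite limits and colimits from Appendix~\ref{app:localization}, and local cartesian closure from Proposition~\ref{prop:pi}. Constant presentations are closed under finite limits, and maps between them are sharp. So $\nabla$ is left exact, and Lemma~\ref{lem:sub} gives the rest of (3).

Over a test object, every monomorphism has the form $(I,\psi)\to(I,\varphi)$. By Lemma~\ref{lem:sub}, all monomorphisms therefore belong to $\M_\lambda$ for the least admissible $\lambda$. Let $\Omega\to U_\lambda$ be the dependent product of the diagonal of the universal family along $\widetilde U_\lambda\times_{U_\lambda}\widetilde U_\lambda\to U_\lambda$. The space of sections of a diagonal is contractible for a monomorphism and empty otherwise. Hence $\Omega$ classifies all monomorphisms.

For inaccessible $\kappa>\lambda'$, the presentation $U_{\lambda'}$ is $\kappa$-small. So $U_{\lambda'}\to1$ and $\Omega\to1$ belong to $\M_\kappa$. Every sharp map is $\kappa$-small for large $\kappa$. With Lemma~\ref{lem:closure}, this proves (1) and (2).

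Part (4) is now the classical argument~\cite{HJP80,Pitts02}. Dependent products and $\Omega$ provide images. By (3), a $P$-valued partial equivalence relation on $I$ is an equivalence relation on a subobject $S\subseteq\nabla I$. The image of its transpose $S\to\Omega^S$ is a zero-type covered by $S$, with the given relation as kernel. Conversely, every zero-type has a cover from such an $S$, and the kernel of that cover is an equivalence relation.

Subobjects of a product of two such zero-types correspond to saturated relations between their covers. Graphs of maps correspond to functional relations. The isomorphism in (3) preserves quantifiers, since they are adjoints to reindexing, so this gives the stated equivalence. In Example~\ref{ex:triposes}(b), relations on $I$ and on $\tau_{\le0}I$ agree because truncation preserves products.
\qed\end{proof}

\subsection{Induced Geometric Morphisms}
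\begin{proof}[of Theorem~\ref{thm:geometric}]
\emph{The left adjoint.}
The transformation $l$ preserves joins. It preserves $\exists$ because $r$ is natural. Both $l\nat_P$ and $r\nat_Q$ are closed under zero and successor, so $l\nat_P=\nat_Q$.

Moreover, $l$ preserves the predicate~\eqref{eq:finite}. One inequality is formal. For the other, let $\psi_m$ be the conjunction in $P$ over the first $m$ points. Then $\psi_0=\top$ and
\[
 \nat(m)\wedge\psi_m\wedge\ex(x(v_m))\vdash\psi_{m+1}.
\]
Apply $l$ and use induction on $m$ in $Q$.

Thus $l:\G_P\to\G_Q$ preserves finite limits, cylinders, and all effective conditions. By (L1) and (L2), it induces a left exact functor $\bar l:\B[P]\to\B[Q]$ commuting with $\nabla$. On presentations, $l$ has a right adjoint $r$, which replaces $\ex$ by $\nat(\dim x)\wedge r\ex(x)$.

\emph{The right adjoint.}
Use a constant gauge admissible for both triposes. If $W\to lT$ is strongly acyclic, then so is $T\times_{rlT}rW\to T$, by adjunction. Consequently an atlas $W$ of a presheaf $M$ on $\G_Q$ gives an atlas $rW$ of $M\circ l$.

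For $Z\in\G_Q$, form $\Res_Z$ with $Y=T=1$, and put $M=\Res_Z\circ l$. The map $M^+(T)\to\Map(\bar l\gamma T,\gamma Z)$ is induced by a functor $\Phi$ to the category of spans $lT\leftarrow Z'\to Z$ with acyclic left leg. As in Proposition~\ref{prop:pi},
\[
 |\Phi/Z'|=(\Res_{Z'}\circ l)^+(T).
\]
The presheaf $\Res_{Z'}\circ l$ has the atlas $T\times_{rlT}rW_{Z'}$, which is acyclic over $T$ by Proposition~\ref{prop:res}. So the comma categories are contractible. Theorem A and Lemma~\ref{lem:represent} show that $\Map(\bar l-,\gamma Z)$ is representable.

If $lr=\id$, then $\G_P\to\G_Q$ is a reflective localization. Hence $\G_P\to\B[Q]$ is a localization, and so is $\bar l$. A right adjoint of a localization is fully faithful.
\qed\end{proof}

\section{Sheaves and Realizability}\label{app:applications}
\subsection{Recognition of Hypersheaves}
\begin{proof}[of Theorem~\ref{thm:sheaves}]
\emph{The tripos.}
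Write $hI=\Map(A-,I)$. Since $\delta=Lh$ is left exact, $P$ has quantifiers satisfying Beck--Chevalley. Choose $\mu$ so that every $A_c$ is $\mu$-compact. Then $h$ sends pure maps to effective epimorphisms, which gives (T1).

By hypothesis, $P$ sends coproducts to products. So (T2) holds with $\Sigma=\coprod_{C,\,\varphi\in P(C)}C$, and $\nat=\top$. Presentations are thus simplicial objects in the category of pairs $(I,\varphi)$. Let $e(I,\varphi)\in\X$ be the subobject $\varphi\subseteq\delta I$. The functor $e$ preserves finite limits and coproducts. Hence it preserves and reflects Kan fibrations and trivial Kan fibrations.

\emph{Realization.}
Put $\Psi Y=|eY|$. Factor a map $f$ as $pj$ by Lemma~\ref{lem:factor}. Levelwise, that construction only adds summands. So $ej$ is a sequential composite of pushouts of coproducts of maps $eH\times\Lambda^n_i\to eH\times\Delta^n$, and $\Psi j$ is an equivalence.

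By Lemma~\ref{lem:calculus}(2) and (K2), $f$ is a weak equivalence exactly when $\Psi f$ is an equivalence. We obtain a conservative functor $\Psi:\B[P]\to\X$. It preserves the terminal object. It preserves pullbacks by (K1), since every cospan has a representative with a Kan fibration as one leg.

\emph{Surjectivity on slices.}
By faithfulness, the representable $y(c)$ is a subobject of $hA_c$. This defines a functor $i(c)=(A_c,Ly(c))$ to pairs. For $D=(I,\varphi)$, the presheaf $\widehat D=\Map(i-,D)$ is $hI\times_{\delta I}eD$. Therefore $L\widehat D\simeq eD$. Extend $i$ by coproducts to coproducts $Q$ of representables. Then $\Map(iQ,D)\simeq\Map(Q,\widehat D)$ and $e(iQ)\simeq LQ$.

Given a presentation $Y$ and a map $Z\to\Psi Y$, form the simplicial presheaf $Z_\bullet=\widehat Y\times_{\Psi Y}Z$. By induction on $n$, attach a cell $y(c)\times\Delta^n$ along $y(c)\times\partial\Delta^n$ for each lifting problem. This gives a trivial Kan fibration $Q\to Z_\bullet$ in which every $Q_n$ is a coproduct of representables. The adjoint map $iQ\to Y$ satisfies
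\[
 \Psi(iQ)\simeq L|Q|\simeq L|Z_\bullet|\simeq|eY\times_{\Psi Y}Z|\simeq Z
\]
over $\Psi Y$. So $\Psi$ is essentially surjective on every slice.

\emph{Full faithfulness.}
Let $f:Y\to T$ be a map of $\B[P]$. A section of $\Psi f$ lifts, as an object over $\Psi Y$, to some $S\to Y$. By conservativity, $S\to T$ is an equivalence. Thus $\Psi$ is surjective on components of section spaces. Path spaces of section spaces are again section spaces, namely of pullbacks of the diagonal. Iterating shows that $\Psi$ is an equivalence on section spaces, and hence on mapping spaces.
\qed\end{proof}

\begin{proof}[of Corollary~\ref{cor:sheaves}]
For (1), let $\C$ be the category of $\mu$-compact objects of $\B$. Then $\B^\wedge$ is a left exact localization of $\PSh(\C)$, and $\delta$ is hypercompletion. Hypercompletion preserves coproducts and subobject lattices.

For (2), let $\C$ be the site. Let $G_c$ be the free group on two letters $a,b$ and on the arrows into $c$. Postcomposition makes this a functor fixing $a$ and $b$. Put $A_c=BG_c$.

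The components of $\Map(A_c,A_d)$ are the conjugacy classes of homomorphisms, and each is the classifying space of the centralizer of the image. The centralizer of $\{a,b\}$ is trivial. So the component of an arrow $c\to d$ is contractible, and two arrows in the same component induce the same homomorphism. They are then equal, by evaluation at the generator $\id_c$. Thus $A$ is faithful. Each $A_c$ is connected, so $\delta$ preserves coproducts.
\qed\end{proof}

\subsection{The Realizability \texorpdfstring{$\infty$}{Infinity}-Topos}
\begin{proof}[of Theorem~\ref{thm:real}]
Put $\E=\B[P_\pca]$ and $\R=\RT_\infty(\B,\pca)$.

\emph{The right adjoint of $\Gamma$.}
The support map $\varphi\mapsto\{i:\exists a\,(a\in\varphi(i))\}$ preserves finite meets. Its right adjoint $S\mapsto S\times\pca$ is also a section of it. Theorem~\ref{thm:geometric} and Corollary~\ref{cor:sheaves} give the localization $\Gamma$. Explicitly, $\Gamma Y=|Y^\sigma|^\wedge$, where $Y^\sigma\subseteq Y$ is the support of the existence predicate.

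The inclusion $Y^\sigma\to Y$ is monic and surjective on existing simplices, hence acyclic. It is the coreflection onto presentations with full support. The colimit in (L3) may therefore be taken over acyclic $S\to Y$ with $S=S^\sigma$. For hypercomplete $I$,
\[
 \Map_\G(S,(I,\top))=\Map_\B(|S|,I)\simeq\Map(\Gamma S,I)\simeq\Map(\Gamma Y,I).
\]
So the right adjoint of $\Gamma$ is the restriction of $\nabla$ to $\B^\wedge$.

\emph{Representability in $\R$.}
Both $\Gamma$ and hypercompletion preserve finite limits and colimits, so $\R$ has them componentwise. For $X\in\R$, write $X_1\in\E$, $X_2\in\B$, and $X_0\in\B^\wedge$ for its components. The two localizations pass to the slices over these objects. Their fully faithful right adjoints $\nabla_X$ and $\iota_X$ are obtained from $\nabla$ and the inclusion by pullback along the units. Hence the three projections from $\R_{/X}$ have right adjoints
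\begin{equation}\label{eq:adjoints}
 Y\mapsto(Y,\iota_X\Gamma Y),\qquad
 J\mapsto(\nabla_XJ^\wedge,J),\qquad
 I\mapsto(\nabla_XI,\iota_XI).
\end{equation}
For $X=1$, the second is the required fully faithful functor $\B\to\R$.

It follows that a presheaf on $\R_{/X}$ is representable whenever it is a pullback of presheaves represented on the three components. The presheaf of sections defining a dependent product has this form, and so does the presheaf of subobjects.

Let $\M^\R_\kappa$ be the class of maps whose first component lies in $\M_\kappa$ and whose second is $\kappa$-small. Its presheaf of families is
\[
 T\longmapsto\Map(T_1,U_\kappa)\times_{\Map(T_0,V')}\Map(T_2,V_\kappa).
\]
Here $V'$ is an object classifier of $\B^\wedge$ that classifies the images of both universal families. This presheaf is representable as well. The classes $\M^\R_\kappa$ are exhaustive. Componentwise, they contain identities and are closed under composition, diagonals, and finite colimits in slices.

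\emph{Closure under dependent products.}
A dependent product in $\R$ is a pullback of the images under~\eqref{eq:adjoints} of the three component products. Products in $\B^\wedge$ are computed in $\B$. It therefore suffices to show that $\nabla$, hypercompletion, and $\Gamma$ preserve small maps for all large inaccessible $\kappa$. Smallness in $\B^\wedge$ is measured in $\B$. For $\nabla$ this holds by definition.

Hypercompletion is a left exact endofunctor of $\B$, and it is $\nu$-accessible for some regular $\nu\ge\mu$. Take $\kappa>\nu$ so large that hypercompletions of $\nu$-compact objects are $\kappa$-small. Then hypercompletion preserves $\kappa$-small objects, since these are $\kappa$-small $\nu$-filtered colimits of $\nu$-compact ones. Let $J\to I$ be $\kappa$-small. A map $C\to I^\wedge$ factors through $(I')^\wedge$ for some $I'\to I$ with $I'$ $\nu$-compact. The pullback of $J^\wedge$ to $C$ is then $C\times_{(I')^\wedge}(J\times_II')^\wedge$, which is $\kappa$-small.

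For $\Gamma$, let $A\to X$ be a $\kappa$-small sharp map of presentations. The functor $\Gamma$ sends the map from the constant presentation on the vertices of $X$ to an effective epimorphism. By locality we may assume that $X=(I,\varphi)$ is constant. Then $\Gamma A\to\Gamma X$ is the hypercompletion of the $\kappa$-small map $|A^\sigma|\to I^\sigma$. This proves that $\R$ is an elementary $\infty$-topos.

Finally, hypercompletion is an equivalence on zero-types. So $\R_{\le0}\simeq\E_{\le0}$, and Theorem~\ref{thm:main}(4) identifies this with the ordinary realizability topos.
\qed\end{proof}

\begin{proof}[of Corollary~\ref{cor:church}]
Take Kleene's algebra on the natural-number object of $\B$. Church's thesis concerns only the zero-types $N$ and $N^N$. In the ordinary realizability topos, $N^N$ is the assembly of total recursive functions, each realized by its indices~\cite{Hyland82,vanOosten08}. Church's thesis is realized by returning the given index together with a search for its computations.

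Parametrized spectra form an $\infty$-topos whose zero-types are sets, and spectra are its full subcategory of objects with contractible base. Apply Theorem~\ref{thm:real} to this $\infty$-topos.
\qed\end{proof}

\end{document}
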